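\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\ga}{\gamma}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Universal Hecke elements for $\SL_n(\Z)$]{Universal Hecke elements for $\SL_n(\Z)$ and automorphic $L$-functions as sums over cones}
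\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hecke operators on the cohomology of $\SL_n(\Z)$, in each degree and with arbitrary coefficients, are sums over the integer matrices of given determinant in finitely many rational polyhedral cones. The cones depend neither on the determinant nor on the coefficients, and they serve for all subgroups at once. This extends formulas of Manin, Zagier and Merel to all ranks and degrees. It follows that the standard $L$-function of every regular algebraic cuspidal representation of $\GL_n$ over $\Q$ is, apart from its ramified factors, a finite sum of zeta functions of cones. For $n=3$ we list the Heilbronn matrices explicitly.
\end{abstract}
\maketitle

\section{Introduction}

Hecke operators on modular forms can be expressed by sums of matrices which do not depend on the weight or on the level. To discuss such sums in any rank $n\ge2$, put $\Gamma=\SL_n(\Z)$ and $\Lambda=\Z[\Gamma]$. Write $M_N$ for the set of $n\times n$ integer matrices of determinant $N>0$, and $R_N$ for the $\Lambda$-bimodule $\Z[M_N]$. For $n=2$, working modulo $\pm1$, Choie and Zagier \cite{CZ,Z90} showed that the Hecke operator $T_N$ acts on period polynomials through any solution $\wT_N$ of
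\begin{equation}\label{cz}
T_N^\infty(1-S)=(1-S)\wT_N+(1-T)Y_N,\qquad \wT_N,Y_N\in R_N.
\end{equation}
Here $S,T$ are the usual generators, and $T_N^\infty$ is the sum of the triangular representatives of $\Gamma\backslash M_N$.

For a single $N$, the Euclidean algorithm solves \eqref{cz}. A finer fact, going back to Manin \cite{M73}, is that \emph{one system of linear inequalities solves it for all $N$}. For instance, one may take the adjoints of Merel's Heilbronn matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in M_N$, defined by $a>b\ge0$, $d>c\ge0$. The Fourier expansion of an eigenform is therefore an indefinite theta series for the form $ad-bc$, taken over a fixed cone \cite{Me}. Pa\c{s}ol and Popa showed that the same elements serve for a wide class of double cosets of finite index subgroups \cite{PP1}. They also found a relation between $\wT_N$ and its adjoint, whose proof led them to cones in which the matrices of determinant $N$ are counted by divisor sums \cite{PP2}. For Heilbronn matrices over imaginary quadratic fields, see \cite{W}.

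For $n\ge3$ one has algorithms instead of formulas. That of Ash and Rudolph \cite{AR} treats the cohomology of degree $\nu=n(n-1)/2$, which contains no cusp forms once $n\ge4$. Gunnells \cite{G} gave a method for degree $\nu-1$ and $n\le4$, and McConnell and MacPherson \cite{MM} treat all degrees by constructing a cell complex for each Hecke operator. We prove that the description by fixed linear inequalities holds in every rank and every degree, over $\Z$.

Let $G=\GL_n^+(\R)$ and $G_\Q=\GL_n^+(\Q)$. By a \emph{cone} we mean a subset of $G$ defined by finitely many conditions $xMy>0$ or $xMy=0$, where $x$ is an integer row and $y$ an integer column. A function $\Phi:G\to\Z$ is \emph{polyhedral} if it is a finite integer combination of characteristic functions of cones. It is \emph{proper} if, for each compact $\Omega\subset G$, it vanishes on $\ga\Omega$ for all but finitely many $\ga\in\Gamma$. We view $\Phi$ as the formal sum $\sum\Phi(M)M$. The proper polyhedral functions then form a $\Lambda$-bimodule $\PP$, and there are bimodule maps
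\[
\PP\to R_N,\qquad \Phi\mapsto\Phi_N=\sum_{M\in M_N}\Phi(M)M .
\]
Fix any resolution of the trivial right module by finitely generated free modules,
\[
P:\quad\cdots\longrightarrow\Lambda^{r_2}\xrightarrow{\ \partial_2\ }\Lambda^{r_1}\xrightarrow{\ \partial_1\ }\Lambda\longrightarrow\Z,\qquad r_0=1,
\]
where the $\partial_k$ are matrices over $\Lambda$ acting on columns.

\begin{theorem}\label{main}
There are $r_k\times r_k$ matrices $\Phi^k$ with entries in $\PP$, for $k\ge0$, such that
\begin{equation}\label{eqmain}
\sum_{\ga\in\Gamma}\Phi^0(\ga M)=1\quad(M\in G),\qquad\quad \Phi^{k-1}\partial_k=\partial_k\Phi^k\quad(k\ge1).
\end{equation}
Consequently, for every $N$ and every right module $V$ over a monoid of matrices containing $\Gamma$ and $M_N$, the operator $T_N$ on $H^k(\Gamma,V)$ is given on cochains $f\in V^{r_k}$ by $f\mapsto f|\Phi^k_N$.
\end{theorem}

For $n=2$ and $\partial_1=(1-S,\,1-T)$, the first entry of $\Phi^0\partial_1=\partial_1\Phi^1$ is \eqref{cz}, with $T_N^\infty$ replaced by the weighted system of representatives $\Phi^0_N$. As in rank two, the same matrices compute the action of double cosets for all subgroups of $\Gamma$ (Corollary \ref{universal}). They also satisfy an adjointness relation like that of \cite{PP2} (Corollary \ref{adjoint}).

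The first identity in \eqref{eqmain} says that $\Gamma\backslash G$ has a signed fundamental domain made of finitely many cones. This is a matrix analogue of Shintani's unit theorem \cite{Sh}. The higher degrees give the following higher rank form of Merel's universal Fourier expansions. A \emph{quasi-polynomial} is a function on integer matrices which is polynomial on each residue class modulo some integer.

\begin{corollary}\label{Lfun}
There are cones $C_1,\dots,C_r$, depending only on $n$ and each containing finitely many integer matrices of any given determinant, with the following property. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over $\Q$, of conductor $q$. Then there are $w\in\frac12\Z$ and quasi-polynomials $\varphi_1,\dots,\varphi_r$ such that, coefficient by coefficient,
\begin{equation}\label{eqL}
\prod_{p\nmid q}L_p(s-w,\pi)=\sum_{j=1}^r\ \sum_{\substack{M\in C_j\\ M\text{ integral}}}\frac{\varphi_j(M)}{(\det M)^s}.
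\end{equation}
\end{corollary}

The proof applies equally to eigenclasses modulo $p$, whether or not they lift to characteristic zero.

The matrices $\Phi^k$ come from homological lifting arguments, and we do not list their cones. The formula which we lift, Proposition \ref{explicit}, is explicit in all ranks and degrees. For $n=3$ its simplest case already sees the cusp forms. Let $\St$ be the Steinberg module, and $[e]\in\St$ the modular symbol of the standard basis. Every element of $V\otimes_\Lambda\St$ is a Manin symbol $p\otimes[e]$, and this group is $H^3(\Gamma,V)$ if $6$ is invertible on $V$. For nonzero $x\in\Z^3$ put
\[
|x|_1=\pm(x_1,x_2,x_3),\qquad |x|_2=\pm(x_2,x_3,x_1),\qquad |x|_3=\pm(x_3,x_1,x_2),
\]
with the signs making the first nonzero entry positive. We compare these triples lexicographically.

\begin{theorem}\label{gl3}
Let $n=3$. Let $\WW_N$ be the set of $W\in M_N$, with columns $w_1,w_2,w_3$ and with first two diagonal entries positive, such that:
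\begin{enumerate}
\item $|w_j|_i<|w_i|_i$ whenever $j\ne i$;
\item for every nonzero $c\in\{0,\pm1\}^3$ there is an $i$ with $|Wc|_i\ge|w_i|_i$.
\end{enumerate}
Then $\WW_N$ is finite, and $T_N(p\otimes[e])=\sum_{W\in\WW_N}p|W\otimes[e]$ for all $V$ and $p\in V$.
\end{theorem}

The cones come from boxes with a lattice point on each face and no nonzero lattice point inside. Such boxes underlie the continued fractions of Voronoi and Minkowski \cite{Mi}. They are defined by comparing values of one linear form at a time, which is why the inequalities are linear. We assemble them into a chain map by the replacement step of Scarf's combinatorial lemma \cite{Sc}. The lexicographic treatment of ties is borrowed from the theory of Shintani cocycles \cite{H}.

In \S\ref{prelim} we use Borel--Serre duality to reduce Theorem \ref{main} to a statement about resolutions of the Steinberg module. We prove that statement in \S\ref{mainsec}, together with Corollary \ref{Lfun} and Theorem \ref{gl3}.

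\section{Preliminary reductions}\label{prelim}

Unadorned tensor products are over $\Lambda$. Polyhedral functions form a ring, and each is constant on the members of a finite partition of $G$ into cones. Rational matrices are dense in every cone, and cones are invariant under positive scalars. Hence $\Phi\in\PP$ is determined by the elements $\Phi_N$.

We begin by showing that the torsion of $\Gamma$ does no harm. Call a left module \emph{cellular} if it is a direct sum of modules $\Lambda\otimes_{\Z[F]}\Z_\chi$, where $F\subset\Gamma$ is finite and $\chi:F\to\{\pm1\}$ is a character.

\begin{lemma}\label{flat}
a) If $B$ is cellular, then $\mathrm{Tor}_i^\Lambda(\PP,B)=0$ for $i>0$, and the map $\PP\otimes B\to\prod_N R_N\otimes B$ is injective.

b) If $C$ is an exact complex of free right $\Lambda$-modules, possibly unbounded, then $C\otimes\PP$ is exact.
\end{lemma}
\begin{proof}
a) Order matrices lexicographically by their entries. For finite $F$, the set
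\[
D=\{M\in G: M>Mf\text{ for all }f\in F,\ f\ne1\}
\]
is a fundamental domain for $G/F$, and $\one_D$ is polyhedral. Let $\PP_D\subset\PP$ be the torsion-free group of functions supported on $D$. Then $\PP\cong\PP_D\otimes_\Z\Z[F]$, which is flat over $\Z[F]$. This gives the vanishing. For $B=\Lambda\otimes_{\Z[F]}\Z_\chi$, the map in question is the injection $\PP_D\to\prod_N\Z[M_N\cap D]$.

b) In the same way, $\PP$ is flat as a left $\Z[F]$-module. The group $\Gamma$ acts with finite stabilizers on the symmetric space $\HH=\SL_n(\R)/\mathrm{SO}(n)$, which is contractible of dimension $d=\nu+n-1$. Tensor the chain complex of an invariant triangulation with $\PP$ over $\Z$, with the diagonal action. This gives a resolution of $\PP$ of length $d$ by direct sums of the flat modules $\Lambda\otimes_{\Z[F]}(\Z_\chi\otimes_\Z\PP)$. Therefore
\[
H_i(C\otimes\PP)=\mathrm{Tor}_{d+1}^\Lambda(C_{i-d-1}/\partial C_{i-d},\PP)=0.\qedhere
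\]
\end{proof}

The Steinberg module $\St$ is the only nonzero reduced homology group, in degree $n-2$, of the Tits building of proper nonzero subspaces of $\Q^n$. A basis $v_1,\dots,v_n$ of $\Q^n$ defines an apartment, with class $[v_1,\dots,v_n]\in\St$. We use two known results.

The first is the theorem of Ash and Rudolph \cite{AR}: the classes of the bases of $\Z^n$ generate $\St$.

The second is due to Borel and Serre \cite{BS}. The space $\HH$ is the interior of a manifold with corners $\overline\HH$ on which $G_\Q$ acts preserving the orientation. The quotient by a torsion-free subgroup $\Delta\subset\Gamma$ of finite index is compact, and the boundary has, equivariantly, the homology of the building. Hence
\begin{equation}\label{bs}
H^j(\Gamma,\Lambda)=H^j_c(\overline\HH,\Z)=\begin{cases}\St&j=\nu,\\0&j\ne\nu,\end{cases}
\end{equation}
compatibly with the action of $G_\Q$, which acts on the left side because it commensurates $\Gamma$. It also follows that $\Z[\Delta]$ has finite global dimension, and that $\Z$ and $\St$ have resolutions by finitely generated free $\Lambda$-modules; see \cite[Ch.~VIII]{Br}.

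Let $Y$ be a set mapping onto the set of lines of an $n$-dimensional $\Q$-vector space. A finite family in $Y$ is \emph{spanning} if its lines span that space. Let $C(Y)$ be the oriented chain complex of the full simplex on $Y$, modulo the simplices which are not spanning. Thus $C_m(Y)$ is generated by alternating symbols $[y_0,\dots,y_m]$. This is a variant of the complex of Lee and Szczarba \cite{LS}, and of the sharbly complex used in \cite{G}.

\begin{lemma}\label{sharbly}
The complex $\cdots\to C_n(Y)\to C_{n-1}(Y)$ is a resolution of the Steinberg module of the vector space. The augmentation takes a symbol to the class of its apartment.
\end{lemma}
\begin{proof}
Sending a non-spanning simplex to its span gives a map of posets to the building. The simplices whose span lies in a given subspace form a full simplex, so this map is a homotopy equivalence by Quillen's fibre lemma. Now apply the exact sequence of the pair, the full simplex on $Y$ being contractible.
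\end{proof}

For a left $G_\Q$-module $E$, define the $\Lambda$-linear map
\[
h_N:E\to R_N\otimes E,\qquad h_N(x)=\sum_{M\in M_N/\Gamma}M\otimes M^{-1}x .
\]
The operator $T_N$ on $V\otimes\St$ is $1\otimes h_N$, followed by the action $V\otimes R_N\to V$. The operator $T_N$ on $H^k(\Gamma,V)$ is induced by any chain map $U:P\to P\otimes R_N$ lifting the map $\Z\to\Z[\Gamma\backslash M_N]$ which sends $1$ to the sum of all cosets. We call such a $U$ a \emph{Hecke map}. It is unique up to homotopy. Since \eqref{eqmain} says in particular that $\Phi_N$ is a Hecke map, it implies the last assertion of Theorem \ref{main}.

For a complex $C$ of finitely generated free modules, let $C^*$ be the complex with $\Hom_\Lambda(C_j,\Lambda)$ in degree $\nu-j$. By \eqref{bs}, the only homology of $P^*$ is $\St$, in degree $0$. If $R$ is a bimodule, a map $t:C\to R\otimes C'$ of left modules is given by matrices over $R$ acting on rows. The same matrices, acting on columns, give the transpose $t^*:C'^*\to C^*\otimes R$. We transpose maps of right modules in the same way.

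\begin{lemma}\label{dual}
If $U$ is a Hecke map, then $U^*:P^*\to R_N\otimes P^*$ induces $h_N$ on $\St$.
\end{lemma}
\begin{proof}
To compute the induced map $H^\nu(\Gamma,\Lambda)\to H^\nu(\Gamma,R_N)$, we may replace $P$ by a free resolution $C$ of $\Z$ over $\Z[G_\Q]$, and take $U(c)=\sum_{M\in\Gamma\backslash M_N}cM^{-1}\otimes M$. A cochain with values in $\Lambda$ has the form $c\mapsto\sum_\ga\phi(c\ga^{-1})\ga$, where $\phi:C\to\Z$ is additive and has finite support on each $\Gamma$-orbit. The action of the commensurator is $(g\phi)(c)=\phi(cg)$. Composition with $U$ gives the cochain
\[
c\mapsto\sum_{M\in M_N}\phi(cM^{-1})M=\sum_{M\in M_N/\Gamma}M\sum_{\ga\in\Gamma}(M^{-1}\phi)(c\ga^{-1})\ga,
\]
which is $h_N(\phi)$.
\end{proof}

\begin{prop}\label{reduction}
Let $A$ and $B$ be resolutions of $\St$ by left $\Lambda$-modules, those of $B$ being cellular. Suppose that there is a $\Lambda$-linear chain map $\tau:A\to\PP\otimes B$ such that $\tau_N:A\to R_N\otimes B$ induces $h_N$ on $\St$ for every $N$. Then Theorem \ref{main} holds.
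\end{prop}
\begin{proof}
Recall that a chain map from a complex of projectives in degrees $\ge0$ lifts, up to homotopy, through any quasi-isomorphism.

Let $Q$ be a resolution of $\St$ by finitely generated free modules. Choose $a:Q\to A$ and $b:Q\to B$ over the identity of $\St$. By Lemma \ref{flat}a), the map $1\otimes b:\PP\otimes Q\to\PP\otimes B$ is a quasi-isomorphism. So there is a chain map
\[
t:Q\to\PP\otimes Q,\qquad(1\otimes b)t\simeq\tau a,
\]
and each $t_N$ induces $h_N$ on $\St$.

Next choose $\alpha:Q\to P^*$ inducing the identity of $\St$, and put $\beta=\alpha^*:P\to Q^*$. The mapping cone of $\alpha$ is an exact complex of free modules. It is contractible over $\Z[\Delta]$, since this ring has finite global dimension. As $\Hom_\Lambda(-,\Lambda)\cong\Hom_{\Z[\Delta]}(-,\Z[\Delta])$, its dual is exact too. Thus $\beta$ is a quasi-isomorphism, and by Lemma \ref{flat}b) so is $\beta\otimes1:P\otimes\PP\to Q^*\otimes\PP$. We obtain a chain map
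\[
\Phi:P\to P\otimes\PP,\qquad(\beta\otimes1)\Phi\simeq t^*\beta .
\]
Its matrices satisfy $\Phi^{k-1}\partial_k=\partial_k\Phi^k$.

Fix $N$ and a Hecke map $U$. By Lemma \ref{dual}, the maps $U^*\alpha$ and $(1\otimes\alpha)t_N$ from $Q$ to $R_N\otimes P^*$ both induce $h_N$. Since $R_N$ is free on each side, the target has homology only in degree $0$, and the two maps are homotopic. Transposing,
\[
(\beta\otimes1)U\simeq t_N^*\beta\simeq(\beta\otimes1)\Phi_N .
\]
Hence $U$ and $\Phi_N$ agree on $H_0$. This means that $\sum_\ga\Phi^0(\ga M)=1$ for all $M\in M_N$, and by scaling for all $M\in G_\Q$.

Finally let $M\in G$. On a compact neighbourhood of $M$ only finitely many $\ga$ contribute, so the sum agrees there with a polyhedral function. That function is constant on a cone containing $M$, and this cone has rational points arbitrarily close to $M$. So the sum is $1$ at $M$.
\end{proof}

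The same duality gives an adjointness relation, for which polyhedrality plays no role. If $U$ is a matrix over $\Z[G_\Q]$, let $U^\vee$ be its transpose with each group element inverted. The matrices $\partial_k^\vee$, acting on rows, form a resolution $P^\vee$ of the left module $\Z$. For $Y=\mathbb P^{n-1}(\Q)$, the projection from the chains of the full simplex to $C(Y)$ defines a morphism $\Z\to\St[n-1]$ in the derived category. Represent it by a chain map $\kappa:P^\vee\to P^*[n-1]$, with matrices $\kappa_k$ of size $r_k\times r_{d-k}$. Put $\Phi_{1/N}=\sum_{M^{-1}\in M_N}\Phi(M)M$.

\begin{corollary}\label{adjoint}
Assume \eqref{eqmain}. For $0<k<d$ there are matrices $Y_1,Y_2$ over $R_N$ with
\[
(\Phi^k_{1/N})^\vee\kappa_k-\kappa_k\Phi_N^{d-k}=\partial_k^\vee Y_1+Y_2\partial_{d-k}.
\]
\end{corollary}
\begin{proof}
The chain map $(\Phi_{1/N})^\vee$ induces $h_N$ on $\Z$, and $\Phi_N^*$ induces $h_N$ on $\St$ by Lemma \ref{dual}. The morphism $\Z\to\St[n-1]$ commutes with $h_N$, because it comes from a map of complexes of $G_\Q$-modules. So the two composites with $\kappa$ agree in the derived category. They are homotopic since $P^\vee$ is a free resolution.
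\end{proof}
\noindent For $n=2$, $k=1$ this has the shape of \cite[Theorem 1]{PP2}, with $\kappa_1$ in the role of $T-T^{-1}$.

\section{Main construction and two applications}\label{mainsec}

We now write down a map $\tau$ as in Proposition \ref{reduction}. Let
\[
X=(\Z^n\setminus\{0\})/\pm1,\qquad B=C(X),\qquad A=C(\Gamma).
\]
Here $g\in\Gamma$ is sent to the line of its first row, and $\ga$ acts on $A$ by $g\mapsto g\ga^{-1}$. By Lemma \ref{sharbly}, $B$ is a resolution of $\St$. It is cellular, since a finite spanning subset of $X$ has finite stabilizer. The complex $A$ resolves the Steinberg module of the space of rows. Taking annihilators of subspaces, and adjusting by a sign depending only on $n$, we identify this module with $\St$ by
\begin{equation}\label{delta}
\delta[\ell_1,\dots,\ell_n]=[v_1,\dots,v_n],\qquad\text{$(v_i)$ the basis dual to $(\ell_i)$.}
\end{equation}
Clearly $\delta[\ell_1M,\dots,\ell_nM]=M^{-1}\delta[\ell_1,\dots,\ell_n]$ for $M\in G_\Q$.

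Order $\R^n$ lexicographically, and put $|x|=\max(x,-x)$ for $x\in\R^n$. For $m\ge n-1$, let $\VV_m$ be the set of spanning tuples $v=(v_0,\dots,v_m)$ of nonzero integer columns all of whose $n\times n$ minors have absolute value at most $n!$. Put
\[
F(v)=\{u\in\Z^n:(u,v_0,\dots,v_m)\in\VV_{m+1}\}.
\]
This set is finite by Cramer's rule. The group $\Gamma$ acts freely on $\VV_m$. There are finitely many orbits, by the Hermite normal form and Cramer's rule. For $g=(g_0,\dots,g_m)\in\Gamma^{m+1}$ and $v\in\VV_m$, let $\CC(g,v)$ be the set of $M\in G$ such that
\begin{equation}\label{cone}
\begin{gathered}
g_iMv_i>|g_iMv_j|\quad\text{for all }i\ne j,\\
\text{for each }u\in F(v)\text{ there is an $i$ with }|g_iMu|\ge g_iMv_i .
\end{gathered}
\end{equation}
These conditions involve only the signs of the coordinates of finitely many vectors $g_iMy$ with $y\in\Z^n$. So $\CC(g,v)$ is a finite disjoint union of cones.

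\begin{prop}\label{explicit}
The functions $\one_{\CC(g,v)}$ belong to $\PP$, and the formula
\[
\tau[g_0,\dots,g_m]=(-1)^{m-n+1}\sum_{v\in\Gamma\backslash\VV_m}\one_{\CC(g,v)}\otimes[v_0,\dots,v_m]
\]
defines a $\Lambda$-linear chain map $A\to\PP\otimes B$. For every $N$, the map $\tau_N$ induces $h_N$ on $\St$.
\end{prop}
\noindent Together with Proposition \ref{reduction}, this proves Theorem \ref{main}. We postpone its proof in order to draw the first consequences.

Let $\Gamma'$ be any subgroup of $\Gamma$, and let $\Sigma\subset G_\Q$ be a union of double cosets of $\Gamma'$ with $\Gamma'\backslash\Sigma$ finite. Let $V$ be a right module over the monoid generated by $\Gamma'$ and $\Sigma$. Since $P$ is also a free resolution over $\Z[\Gamma']$, the group $H^k(\Gamma',V)$ is computed by cochains $f=(f_i)_{1\le i\le r_k}$, where $f_i:\Gamma\to V$ and $f_i(\ga h)=f_i(\ga)|h$ for $h\in\Gamma'$.

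\begin{corollary}\label{universal}
The Hecke operator of $\Sigma$ on $H^k(\Gamma',V)$ is induced by
\begin{equation}\label{equniv}
(f|\Sigma)_j(\ga)=\sum_{i}\sum_{\ga'\in\Gamma/\Gamma'}\sum_{M\in\Sigma}\Phi^k_{ij}(\ga'M\ga^{-1})\,f_i(\ga')|M .
\end{equation}
\end{corollary}
\begin{proof}
For $x\in P$ and $M\in G$, write the part of $\Phi x$ supported on $\Gamma M$ as $U_M(x)M$. On the standard basis $(e_j)$ of $P_k$ this reads
\[
U_M(e_j\ga)=\sum_i\sum_{\ga'\in\Gamma}\Phi^k_{ij}(\ga'M\ga^{-1})\,e_i\ga',
\]
and the sum is finite by properness. By \eqref{eqmain}, $U_M$ is a chain map of complexes of abelian groups inducing the identity on $\Z$. Moreover $U_{hMh'}(xh')=U_M(x)h^{-1}$ for $h,h'\in\Gamma$. Hence $x\mapsto\sum_{M\in\Gamma'\backslash\Sigma}U_M(x)\otimes M$ is a $\Gamma'$-linear chain map $P\to P\otimes_{\Z[\Gamma']}\Z[\Sigma]$ lifting the sum of the cosets. Composing it with $f$ gives \eqref{equniv}.
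\end{proof}

\begin{proof}[Proof of Corollary \ref{Lfun}]
For $N$ prime to $q$, let $\Sigma_N\subset M_N$ consist of the matrices whose last row is $(0,\dots,0,1)$ modulo $q$. Put $\Sigma_N=\emptyset$ for the other $N$, and $\Gamma'=\Sigma_1$. A regular algebraic cuspidal representation of conductor $q$ contributes to the cohomology of $\Gamma'$ with coefficients in an algebraic representation \cite[\S3.5]{Cl}. The series $\sum_N\Sigma_NN^{-s}$ of Hecke operators has the Euler factors of the standard $L$-function \cite{Ta}. Thus there are $k\le\nu$, an algebraic representation $V$ of $\GL_n(\mathbb C)$, and a nonzero class $[f]\in H^k(\Gamma',V)$ with
\[
[f]|\Sigma_N=\lambda(N)[f],\qquad\sum_N\lambda(N)N^{-s}=\prod_{p\nmid q}L_p(s-w,\pi)
\]
for some $w\in\frac12\Z$. After twisting by a power of the determinant, which only shifts $w$, we may assume that $V$ is polynomial.

The space of cochains is finite dimensional. Choose a linear form $\xi$ on it which kills the coboundaries and has $\xi(f)=1$, so that $\lambda(N)=\xi(f|\Sigma_N)$. In \eqref{equniv} let $\ga,\ga'$ run over fixed coset representatives, and substitute $W=\ga'M\ga^{-1}$. For $W\in M_N$, the condition $M\in\Sigma_N$ depends only on $W$ modulo $q$, while $f_i(\ga')|M$ is a polynomial in $W$. Therefore
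\[
\lambda(N)=\sum_{W\in M_N}\sum_{i,j}\Phi^k_{ij}(W)\,\psi_{ij}(W)
\]
with quasi-polynomials $\psi_{ij}$ independent of $N$. Partition the union of the sets $\{\Phi^k_{ij}\ne0\}$, for all $k\le\nu$, into finitely many cones on which all these functions are constant. These cones depend only on $n$, and \eqref{eqL} follows.
\end{proof}
\noindent The last paragraph is valid for an eigenclass over any field and in any degree $k$, with cones depending on $n$ and $k$.

We turn to Proposition \ref{explicit}. By an \emph{ordering} we mean a pair $\omega=(\ell,<)$, where $\ell$ is a nonzero real row and $<$ is a total order on $X$ such that $|\ell u|<|\ell v|$ implies $u<v$. An invertible real matrix $W$ defines an ordering $\omega(W)$: its row $\ell$ is the first row of $W$, and $u<v$ means $|Wu|<|Wv|$.

Given orderings $\omega_i=(\ell_i,<_i)$ for $0\le i\le m$, we follow Scarf and call $(v_0,\dots,v_m)\in X^{m+1}$ \emph{primitive} if
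\begin{gather}
v_j<_iv_i\quad\text{for all }j\ne i,\tag{S1}\label{S1}\\
\text{no $u\in X$ satisfies $u<_iv_i$ for all $i$.}\tag{S2}\label{S2}
\end{gather}
To a spanning tuple satisfying \eqref{S1} we attach the symmetric convex set
\[
\Pi=\{x\in\R^n:|\ell_ix|\le a_i\text{ for all }i\},\qquad a_i=|\ell_iv_i| .
\]
It contains all the $\pm v_j$, so all the $a_i$ are positive. Every nonzero integer point in its interior violates \eqref{S2}.

\begin{lemma}\label{mink}
a) If $v$ is spanning and primitive, then $\mathrm{vol}\,\Pi\le2^n$, the $\ell_i$ span, and $v\in\VV_m$.

b) If the $\ell_i$ are rational, there are finitely many spanning primitive tuples.

c) If $v\in\VV_m$ satisfies \eqref{S1} but not \eqref{S2}, then some $u\in F(v)$ violates \eqref{S2}.
\end{lemma}
\begin{proof}
a) The volume bound is Minkowski's convex body theorem, and it forces the $\ell_i$ to span. The convex hull of $\pm x_1,\dots,\pm x_n$ has volume $2^n|\det(x_1,\dots,x_n)|/n!$, which gives the bound on the minors.

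b) The $a_i$ are positive and have bounded denominators, so $\Pi$ contains a fixed ball about $0$. A convex set of bounded volume containing a fixed ball lies in a fixed larger ball.

c) For $u$ violating \eqref{S2}, let $K_u\subset\Pi$ be the convex hull of $\pm u$ and the $\pm v_j$. Choose $u$ so that $K_u$ has as few integer points as possible, and suppose $u\notin F(v)$. Then some minor involving $u$ exceeds $n!$ in absolute value. So $u$ lies outside the convex hull of the $\pm v_j$, and it is a vertex of $K_u$. Also $\mathrm{vol}\,K_u>2^n$, so the interior of $K_u$ contains an integer point $u'\ne0$. This point violates \eqref{S2}, and $K_{u'}\subset K_u\setminus\{u\}$, a contradiction.
\end{proof}

Let $\OO$ be the set of orderings with rational $\ell$, mapped to the line of $\ell$. For $\omega_0,\dots,\omega_m\in\OO$, let $s(\omega_0,\dots,\omega_m)\in C_m(X)$ be the sum of the symbols of all spanning primitive tuples. It is alternating in the $\omega_i$. It vanishes if two of them coincide, by \eqref{S1}, or if the $\ell_i$ do not span, by Lemma \ref{mink}a). We thus have a map $s:C(\OO)\to C(X)$. The first part of the next lemma is Scarf's replacement step \cite{Sc}, with signs; for a treatment of that step in terms of chains, see \cite{I}.

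\begin{lemma}\label{scarf}
We have $\partial s=-s\partial$, and $s$ induces the map $\delta$ of \eqref{delta} on $H_{n-1}$.
\end{lemma}
\begin{proof}
We may assume that the $\ell_i$ span. Let $\sigma\subset X$ be a spanning set with $m$ elements, and let $y_i$ be its largest element for $<_i$. We compute the contribution of $\sigma$ to
\begin{equation}\label{sum}
\partial s(\omega_0,\dots,\omega_m)+\sum_{c=0}^m(-1)^cs(\omega_0,\dots,\widehat{\omega_c},\dots,\omega_m).
\end{equation}
The set $\sigma$ can occur as the $c$-th face of a primitive tuple, or as a primitive tuple for the orderings other than $\omega_c$. In both cases it occurs as the tuple $(y_i)_{i\ne c}$, with the sign $(-1)^c$, and
\begin{equation}\label{dom}
\text{no $u\in X$ satisfies $u<_iy_i$ for all $0\le i\le m$.}
\end{equation}
So assume \eqref{dom}. Each element of $\sigma$ is then one of the $y_i$, since it would otherwise contradict \eqref{dom}. Hence there is exactly one coincidence $y_a=y_b$ with $a<b$, and only $c=a,b$ can contribute. For these $c$ put
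\[
X_c=\{u\in X:u<_iy_i\text{ for all }i\ne c\}.
\]
There are two cases.
\begin{enumerate}
\item $X_c$ is empty. Then $(y_i)_{i\ne c}$ is primitive for the orderings other than $\omega_c$. By \eqref{S1} it is not the $c$-th face of a primitive tuple.
\item $X_c$ is not empty, so that $(y_i)_{i\ne c}$ is not primitive. As the $\ell_i$ span, each element of $X_c$ has finitely many predecessors in $X_c$ for $<_c$. So $X_c$ has a least element $z$. We have $z\notin\sigma$, and $z>_cy_c$ by \eqref{dom}. Inserting $z$ in position $c$ gives a primitive tuple, and by \eqref{S1}, \eqref{S2} no other element does.
\end{enumerate}
In either case $c$ contributes exactly once. The contribution of $\sigma$ to \eqref{sum} is therefore
\[
\sum_{c=a,b}(-1)^c[y_0,\dots,\widehat{y_c},\dots,y_m]=\partial[y_0,\dots,y_m]=0 .
\]

For the second assertion, by the theorem of Ash and Rudolph it suffices to take rows $\ell_1,\dots,\ell_n$ forming a $\Z$-basis, with dual basis $v_1,\dots,v_n$. By Lemma \ref{sharbly} the class of $[\omega_1,\dots,\omega_n]$ depends only on the $\ell_i$. So we may choose $<_i$ in such a way that $v_i$ is the least $u\in X$ with $\ell_iu\ne0$. Then $(v_i)$ is primitive. Let $(x_i)$ be any spanning primitive tuple, so that $\ell_jx_j\ne0$ for all $j$. We have $v_i<_jx_j$ for $j\ne i$, hence $v_i\ge_ix_i$ by \eqref{S2}, and so $x_i=v_i$. Thus $s(\omega_1,\dots,\omega_n)=[v_1,\dots,v_n]$.
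\end{proof}

\begin{proof}[Proof of Proposition \ref{explicit}]
By Lemma \ref{mink}c), we have $M\in\CC(g,v)$ if and only if $v$ is primitive for the orderings $\omega(g_iM)$ and $g_iMv_i>0$ for all $i$.

We first check properness. Let $\ell_i$ be the first row of $g_i$, and let $M\in\CC(g,v)$. The set $\Pi=\{x:|\ell_iMx|\le a_i\}$ contains the $\pm v_j$ and has volume at most $2^n$. So it lies between two balls about $0$ which depend only on $v$. The same is then true of its polar body, which is the convex hull of the rows $\pm\ell_iM/a_i$. These rows are therefore bounded, and some $n$ of them, with indices in a set $J$, have determinant bounded away from $0$. Hence the $\ell_i$, $i\in J$, are independent, and
\[
\prod_{i\in J}\|\ell_iM\|\le c(g,v)\det M .
\]
If $M\in\ga\Omega$ with $\Omega$ compact, this bounds the nonzero integer rows $\ell_i\ga$ for $i\in J$. Only finitely many $\ga$ are possible, so $\one_{\CC(g,v)}\in\PP$.

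We have $\CC(g,\ga v)=\CC(g,v)\ga^{-1}$ and $\CC(g\ga^{-1},v)=\ga\,\CC(g,v)$. The first equality shows that the terms of $\tau[g]$ do not depend on the representatives $v$, and the second that $\tau$ is $\Lambda$-linear. The formula is alternating in $g$. All the sets $\CC(g,v)$ are empty if $g$ has a repetition or is not spanning. So $\tau$ is well defined on $A$.

The sum $\tau_N[g]$ runs over the pairs $(M,v)$ with $M\in M_N\cap\CC(g,v)$, modulo the action $(M,v)\mapsto(M\ga^{-1},\ga v)$, which is free on each factor. We may thus fix representatives for $M$ instead of $v$. By Lemma \ref{mink}a), each spanning primitive tuple has exactly one lift $v\in\VV_m$ with all $g_iMv_i>0$. Consequently
\begin{equation}\label{tauN}
\tau_N[g_0,\dots,g_m]=(-1)^{m-n+1}\sum_{M\in M_N/\Gamma}M\otimes s\big(\omega(g_0M),\dots,\omega(g_mM)\big).
\end{equation}
By Lemma \ref{scarf} each $\tau_N$ is a chain map, and by the injectivity in Lemma \ref{flat}a) so is $\tau$. On homology, \eqref{tauN} sends $x=\delta[\ell_0,\dots,\ell_{n-1}]$ to
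\[
\sum_{M\in M_N/\Gamma}M\otimes\delta[\ell_0M,\dots,\ell_{n-1}M]=\sum_{M\in M_N/\Gamma}M\otimes M^{-1}x=h_N(x).\qedhere
\]
\end{proof}

For $n=2$, $m=1$ and the two coordinate forms, conditions \eqref{S1} and \eqref{S2} on the columns of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, with $a,d>0$, become $a>|b|$, $d>|c|$, $bc<0$ away from the walls. This is the adjoint of the cone used by Zagier \cite{Z90}. Our last task is the corresponding computation for $n=3$. The geometry in it is that of Minkowski \cite{Mi}; we give the argument so as to cover ties.

\begin{proof}[Proof of Theorem \ref{gl3}]
Let $g_1,g_2,g_3\in\Gamma$ be the cyclic permutation matrices with $|x|_i=|g_ix|$, so that $[g_1,g_2,g_3]$ represents $[e]$. By \eqref{tauN}, $h_N[e]$ is a finite sum of terms $M\otimes[v_1,v_2,v_3]$. There is one term for each lattice $L=M\Z^3$ of index $N$ and each spanning triple $w_j=Mv_j$, taken up to signs, which is primitive in $L$ for the orders $|\cdot|_i$. We claim that these triples are exactly the bases of $L$ satisfying (1) and (2).

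Granting the claim, choose the signs in the unique way for which $W=(w_1,w_2,w_3)\in\WW_N$. Then $M^{-1}W\in\Gamma$, and the term equals $W\otimes[e]$. Thus $h_N[e]=\sum_{W\in\WW_N}W\otimes[e]$, which proves the theorem.

Each direction of the claim uses finitely many comparisons. We may therefore replace $|x|_i$ by $|\lambda_i(x)|$, where $\lambda_i(x)=x_i+\varepsilon x_{i+1}+\varepsilon^2x_{i+2}$, with indices modulo $3$ and $\varepsilon>0$ small. For a spanning triple satisfying (1), put
\[
b_{ij}=\frac{\lambda_i(w_j)}{\lambda_i(w_i)},\qquad K=\Big\{t\in\R^3:\Big|\sum_jb_{ij}t_j\Big|<1\text{ for all }i\Big\}.
\]
Then $b_{ii}=1$, and $|b_{ij}|<1$ for $j\ne i$. The open convex set $K$ contains all $t$ with $\|t\|_1\le1$, except for the six vectors $\pm e_j$, which lie on its boundary.

Suppose that the triple is primitive, so that (1) and (2) hold, but is not a basis. Then $Wt\in L$ for some $t\ne0$ with all $|t_j|\le\frac12$. Every such $t$ lies outside $K$, so $\|t\|_1>1$. The reduction of $2t$ modulo $\Z^3$ has norm at most $3-2\|t\|_1<1$, and must vanish. Hence all $|t_j|=\frac12$, and $W$ maps the four points $\frac12(1,\pm1,\pm1)$ into $L$. Each of the three inequalities defining $K$ fails for at most one of these points. So one of them lies in $K$, contradicting \eqref{S2}.

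Conversely, suppose that a basis satisfies (1) and (2) but is not primitive. Then $K$ contains an integer vector $c\ne0$, and no nonzero vector of $\{0,\pm1\}^3$. After a signed permutation of the coordinates, and the same one of the rows of $(b_{ij})$, we may assume $c_1\ge c_2\ge c_3\ge0$. For nonzero $u\in\{0,1\}^3$, convexity gives
\[
\frac{c_1u}{1+\|c_1u-c\|_1}\in K .
\]
Since $u\notin K$, we get $c_1\le\|c_1u-c\|_1$. The choices $u=(1,0,0)$, $(1,1,0)$, $(1,1,1)$ yield $c_1=c_2+c_3$ and $c_2=c_3$. Hence $(2,1,1)\in K$, and so
\[
b_{12}+b_{13}<-1,\qquad 2b_{21}+b_{23}<0,\qquad 2b_{31}+b_{32}<0 .
\]
In particular $b_{12},b_{13}<0$. As $(1,1,1)\notin K$, we may assume by symmetry that $b_{21}+b_{23}\ge0$, whence $b_{21}<0<b_{23}$. As $(1,1,0)\notin K$, we must then have $|b_{31}+b_{32}|\ge1$. So $b_{31}$ and $b_{32}$ have the same sign, and it is negative. But now $(1,0,1)$ satisfies all three inequalities defining $K$, a contradiction.
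\end{proof}

\end{document}
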